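\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\bz}{\mathbf z}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diam}{\operatorname{diam}}

\title[Collisions of solitary waves]{On the inelasticity of collisions of solitary water waves}
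\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider one solitary gravity wave overtaking another in water of finite depth. The flow is two-dimensional and irrotational, and it is governed by the full Euler equations. We prove that two waves of small amplitude never collide elastically: no smooth solution is asymptotic to their sum at both time infinities. The ratio of the amplitudes is arbitrary and no rate of convergence is assumed. On the whole branch leading from the laminar flow to the extreme wave, the same holds for all pairs outside a proper analytic subset, provided that the waves are linearly stable or that the incoming state is approached at the natural exponential rate. The obstruction is a long wave emitted in the opposite direction.
\end{abstract}

\maketitle

\section{Introduction}

We study two-dimensional irrotational motion of water under gravity over a horizontal bottom, without surface tension. The units are chosen so that the acceleration of gravity and the undisturbed depth equal one. At a given time the water domain and the free surface are
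$$
D_\eta=\{x\in\R,\ 0<y<1+\eta(x)\},\qquad S_\eta=\{x\in\R,\ y=1+\eta(x)\}.
$$
The state of the fluid is the pair $U=(\eta,q)$, where $q$ is the $x$-derivative of the trace of the velocity potential on $S_\eta$. The velocity is $(u,v)=(\Psi_y,-\Psi_x)$, where
\begin{equation}\label{psi}
\Delta\Psi=0\ \text{in $D_\eta$},\qquad \Psi_y-\eta_x\Psi_x=q\ \text{on $S_\eta$},\qquad \Psi=0\ \text{for $y=0$}.
\end{equation}
The kinematic and dynamic boundary conditions take the form
\begin{equation}\label{ww}
U_t+\partial_x\cF(U)=0,\qquad \cF(U)=\Big(\Psi,\ \eta+uq-\tfrac12(u^2+v^2)\Big)\Big|_{S_\eta}.
\end{equation}
Let $H^k_a$ be the space with the norm $\|h\|_{k,a}=\|e^{ax}h\|_{H^k(\R)}$, and let $H^\infty_a=\bigcap_kH^k_a$. The index $a=0$ is omitted. By a solution of \eqref{ww} we mean a function $U\in C^1(\R;H^\infty)$ with $\eta>-1$.

A solitary wave is a non-zero solution $Q(x-ct)$ with $c>0$ and $u<c$. It is known that $1<c<\sqrt2$, that $\eta>0$, and that $Q$ is even after a translation, see \cite{AT,CS,KP,KLW}. We always take $Q$ even. Its rate of decay $\kappa\in(0,\pi/2)$ is determined by
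$$
c^2=\frac{\tan\kappa}{\kappa}.
$$
We consider the branch of solitary waves whose bifurcations were studied in \cite{Pl} and, for flows with vorticity, in \cite{K1,K2}. We use it in the following form, see \cite{CWW} and, for the conformal variables, \cite{HW}.

\begin{theorem}\label{Tbranch}
There is a continuous curve $(Q(s),c(s))$, $s>0$, of solitary waves with the following properties. For small $s$ it consists of the classical waves of small amplitude, which are parametrized by $c\downarrow1$. Along a sequence $s_j\to\infty$ the waves approach stagnation. Near every point the curve has a reparametrization in which $c$ and the conformal profile $Y\in C^3_b(\R)\cap C_0(\R)$ (see Sect.~\ref{Sprof}) are real analytic.
\end{theorem}

In the frame moving with the wave, the linearization of \eqref{ww} is $h_t=\cA h$, where
$$
\cA=\partial_x\big(c-\cF'(Q)\big).
$$
Put $J(\eta,q)=(q,\eta)$. We call $Q$ \emph{linearly stable} if it belongs to a smooth family parametrized by $c$ and the following holds for some $a_0\in(0,\kappa)$.
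\begin{itemize}
\item $\cA$ generates a $C_0$-semigroup in the weighted energy norm $\|h_1\|_{0,a_0}+\|h_2-(vh_1)'\|_{-1/2,a_0}$.
\item Zero is an eigenvalue of algebraic multiplicity two, with root vectors $Q'$ and $\partial_cQ$.
\item The semigroup decays exponentially on the complementary spectral subspace, which consists of the vectors orthogonal to $JQ$ and $\int_{-\infty}^xJ\partial_cQ$.
\end{itemize}

\begin{theorem}[Pego and Sun {\cite[Theorem 3.1]{PS}}]\label{TPS}
The wave $Q(s)$ is linearly stable for small $s$.
\end{theorem}

Let $Q_1$ and $Q_2$ be solitary waves with speeds $c_1>c_2$ and rates of decay $\kappa_1>\kappa_2$. A solution $U$ is an \emph{elastic collision} of $Q_1$ and $Q_2$ if there are constants $x_j^\pm$ such that
\begin{equation}\label{el}
r^\pm(t):=U(t)-\sum_{j=1}^2Q_j(\cdot-c_jt-x_j^\pm)\to0\quad\text{in $H^\infty$ as $t\to\pm\infty$}.
\end{equation}
Equivalently, the convergence holds in $L^2$ and all Sobolev norms of $U$ stay bounded. For the Korteweg--de Vries equation every pair of solitary waves with different speeds has such a collision, and this is why they are called solitons. Our main result is that water waves do not have this property, however small they are.

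\begin{theorem}\label{T1}
There exists $s_*>0$ such that no two waves $Q(s_1)$, $Q(s_2)$ with $s_1,s_2<s_*$ and different speeds have an elastic collision.
\end{theorem}

To state the result for waves of arbitrary amplitude we put
$$
\lambda=\kappa_2(c_1-c_2).
$$
The overlap of the two waves in \eqref{el} is of order $e^{-\lambda|t|}$. Hence the natural rate of convergence is
\begin{equation}\label{rate}
\|r^-(t)\|_{k}=O(e^{\theta t})\quad\text{as $t\to-\infty$, for all $k$ and all $\theta<\lambda$}.
\end{equation}
A subset of an open interval is called discrete if it has no accumulation points in this interval.

\begin{theorem}\label{T2}
There is a discrete set $S\subset(0,\infty)$, and for every $s\notin S$ a discrete set $E_s\subset(1,c(s))$, with the following property. Let $Q_1=Q(s)$, $s\notin S$, and let $Q_2$ be any solitary wave with speed $c_2\in(1,c(s))\setminus E_s$. Then

{\rm (i)} $Q_1$ and $Q_2$ have no elastic collision satisfying \eqref{rate};

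{\rm (ii)} if $Q_1$ and $Q_2$ are linearly stable, they have no elastic collision at all.
\end{theorem}

\begin{remark}
(i) For $t\ge0$ the proofs use only that $U(t)$ is bounded in $H^\infty$, that the depth is bounded away from zero, and that $\|U(t)\|_{L^2(x<c't)}\to0$ for every $c'<c_2$. So a solution which starts as a pure pair of waves either loses uniform regularity or leaves energy behind a ray slower than both waves.

(ii) Linear stability is proved only for small waves. The computations in \cite{Ta} indicate stability up to the amplitude $0.78$, while the extreme wave has amplitude $0.83$.

(iii) We do not know whether the exceptional sets in Theorem \ref{T2} are empty. Head-on collisions and flows with vorticity are not treated here.
\end{remark}

The proof compares two descriptions of the solution far behind the waves. First, the absence of radiation as $t\to+\infty$ forces the solution to decay there at every rate below $\kappa_2/2$ (Sect.~\ref{Sloc}). Second, long before the collision the tail of $Q_2$ is scattered by $Q_1$. This produces a wave running to the left, whose rate of decay is less than $\kappa_2/5$. Its amplitude is proportional to a coefficient $\cR$ defined by a spectral problem for $\cA$, and the two descriptions are compatible only if $\cR=0$ (Sect.~\ref{Sspec}). In Sect.~\ref{Ssmall} we show that
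\begin{equation}\label{Ras}
\cR=\Big(\frac49+o(1)\Big)\kappa_1^3\,(1+\rho)^2\frac{\pi\rho}{\sin\pi\rho}\quad\text{as $\kappa_1\to0$, uniformly in $\rho=\frac{\kappa_2}{\kappa_1}\in(0,1)$}.
\end{equation}
In Sect.~\ref{Sproof} we derive \eqref{rate} from linear stability and continue $\cR$ analytically along the branch, through its bifurcation points.

The Korteweg--de Vries approximation, justified in \cite{Cr,SW}, shows that collisions of small waves are elastic to leading order on the time scale of this approximation. The deviation from elasticity was studied by formal expansions, numerically and experimentally, see \cite{FR,ZS,CG}. In particular, Craig, Guyenne, Hammack, Henderson and Sulem \cite{CG} found a residual which is non-zero but remarkably small. On a periodic domain, Wilkening \cite{Wi} computed overtaking collisions which appear to be exactly elastic. For strong surface tension, solutions which are pure at one time infinity were constructed in \cite{MRT}. We are not aware of an earlier proof of inelasticity for the Euler equations.

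For the quartic Korteweg--de Vries equation, inelasticity was proved by Martel and Merle \cite{MM1,MM2,MM3}. The idea of playing a slowly decaying tail against a monotonicity formula is due to them \cite{MM3}. Here the tail belongs to the second direction of propagation, which is absent in their model. The use of exponential weights for the linearized flow comes from \cite{PW,PS}.

\section{Dispersion equation and asymptotics of solitary waves}

\subsection{Dispersion equation}

We describe Fourier multipliers by their action on $e^{zx}$. Let $D=-i\partial_x$, $N=D\tanh D$ and $K=D\coth D$. Then $N$ and $K$ act as $-z\tan z$ and $z\cot z$. The function
$$
\sigma(z)=z\Big(\frac{\tan z}{z}\Big)^{1/2}
$$
is odd and holomorphic for $|\re z|<\pi/2$, and it is imaginary for imaginary $z$. On $(0,\pi/2)$ the quotient $\sigma(a)/a$ increases from $1$ to $\infty$, and $c=\sigma(\kappa)/\kappa$.

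\begin{lemma}\label{Ldisp}
If $0<a<\pi/2$ and $k\in\R\setminus\{0\}$, then $|\re\sigma(a+ik)|<\sigma(a)$.
\end{lemma}

\begin{proof}
Let $p_n=(n-\frac12)\pi$. Then
$$
\sigma(z)^2=\sum_{n\ge1}\frac{2z^2}{p_n^2-z^2}=\int_0^\infty\sinh^2\frac{z\tau}2\,j(\tau)\,d\tau,\qquad j(\tau)=4\sum_{n\ge1}p_ne^{-p_n\tau}>0.
$$
Since $2(\re w)^2=|w^2|+\re w^2$, the triangle inequality gives
\[
(\re\sigma(a+ik))^2\le\int_0^\infty\sinh^2\frac{a\tau}2\cos^2\frac{k\tau}2\,j(\tau)\,d\tau<\sigma(a)^2.\qedhere
\]
\end{proof}

Let $\cA_0=\partial_x(c-\cF'(0))$. We have $\cF'(0)h=(K^{-1}h_2,h_1)$, and hence
\begin{equation}\label{free}
\cA_0\big(e^{zx}e_\pm(z)\big)=(cz\mp\sigma(z))\,e^{zx}e_\pm(z),\qquad e_\pm(z)=(1,\pm z/\sigma(z)).
\end{equation}
The signs $+$ and $-$ correspond to waves running to the right and to the left. By Lemma \ref{Ldisp},
\begin{equation}\label{freedec}
\|e^{t\cA_0}h\|_{k,a}\le Ce^{-(ca-\sigma(a))t}\|h\|_{k+1,a}\quad\text{for $t\ge0$, $0<a<\kappa$},
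\end{equation}
and here $ca-\sigma(a)>0$.

For $\mu>0$ let $\nu(\mu)\in(0,\pi/2)$ be the root of the equation
$$
c\nu+\sigma(\nu)=\mu .
$$
If $c=c_1$, then the inequality $c_1<\sqrt2$ gives
\begin{equation}\label{nu}
\nu(\lambda)<\frac{\lambda}{c_1+1}<\kappa_2\frac{c_1-1}{c_1+1}<\frac{\kappa_2}5 .
\end{equation}
Put
$$
\gamma=c^{-2},\qquad\Lambda=\mu/c,\qquad\Delta_\Lambda(z)=(z-\Lambda)^2-\gamma\sigma(z)^2 .
$$

\begin{lemma}\label{Lroots}
If $\re\mu>0$, then $\Delta_\Lambda$ has no zeros with $0\le\re z<\nu(\re\mu)$. If $\mu>0$ and $\delta>0$ is small, its only zero with $0\le\re z\le\nu(\mu)+\delta$ is the simple zero $\nu(\mu)$.
\end{lemma}

\begin{proof}
A zero satisfies $\mu=cz\pm\sigma(z)$. Take real parts, apply Lemma \ref{Ldisp}, and note that $\Delta_\Lambda(z)\sim z^2$ as $|\operatorname{Im}z|\to\infty$.
\end{proof}

\subsection{Solitary waves in conformal variables}\label{Sprof}

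We map the strip of unit width conformally and symmetrically onto the water domain of a solitary wave. The surface is then parametrized as $(X(\alpha),1+Y(\alpha))$, $\alpha\in\R$, where $X'=1+KY$. On the surface
\begin{equation}\label{conf}
m:=X'^2+Y'^2=\frac1{1-2\gamma Y},\qquad c-u=\frac{cX'}m,\qquad v=-\frac{cY'}m,\qquad q=c\Big(1-\frac1{X'}\Big).
\end{equation}
The first relation is Bernoulli's law. It implies Babenko's equation
\begin{equation}\label{bab}
(K-\gamma)Y=\gamma\big(\tfrac12K(Y^2)+YKY\big).
\end{equation}
We shall also use the even functions
\begin{equation}\label{P}
P=\gamma mX'+\Big(\arctan\frac{Y'}{X'}\Big)',\qquad\widetilde P=P-\gamma,\qquad\widetilde m=m-1 .
\end{equation}
The following facts are essentially known, see \cite{AT,CS,PS}.

\begin{lemma}\label{Lprof}
{\rm (i)} There are $A>0$ and $\delta>0$ such that, together with all derivatives,
$$
Q(x)=Ae^{-\kappa|x|}e_+(\kappa)+O(e^{-(\kappa+\delta)|x|})\quad\text{as $|x|\to\infty$}.
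$$

{\rm (ii)} For small waves $Y(\alpha)=\frac13\kappa^2\Theta_\kappa(\kappa\alpha)$, where for every $j\ge0$
$$
\sup_\xi e^{|\xi|}\big|\partial_\xi^j(\Theta_\kappa-\Theta)\big|\to0\quad\text{as $\kappa\to0$},\qquad\Theta(\xi)=\cosh^{-2}(\xi/2).
$$

{\rm (iii)} Let $a<\kappa(s_0)$. In the analytic parametrization near $s_0$, the functions $e^{a|\alpha|}\widetilde m$ and $e^{a|\alpha|}\widetilde P$ are analytic with values in $L^\infty$.
\end{lemma}

\begin{proof}
In the strip $|\re z|<\pi/2$ the symbol $z\cot z-\gamma$ has only the simple zeros $\pm\kappa$. Write \eqref{bab} as $Y=T(Y)Y$, where
$$
T(Y)g=\gamma(K-\gamma)^{-1}\big(\tfrac12K(Yg)+YKg\big).
$$
For $|a|<\kappa$ and $k\ge2$, the norm of $T(Y)$ in the weighted H\"older space $e^{a\alpha}C^{k,1/2}$ is at most $C\|Y\|_{C^{k,1/2}}$. Split $Y=Y_0+Y_1$, where $Y_0$ has compact support and $Y_1$ is small. Then $Y=(I-T(Y_1))^{-1}T(Y_0)Y$ belongs to all these spaces. For $k=2$ this bound is locally uniform for complex values of the analytic parameter, which proves (iii).

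The right-hand side of \eqref{bab} therefore decays at a rate greater than $\kappa$. Shifting the contour in the Fourier inversion formula across the poles $\pm\kappa$ and using \eqref{conf}, we obtain (i). The constant $A$ is a positive multiple of
$$
\int e^{\kappa\alpha}\big(\tfrac\gamma2Y^2+YKY\big)\,d\alpha .
$$
This integral is positive by Plancherel's theorem, since $\re(z\cot z)>0$ for $|\re z|=\kappa/2$.

By \cite[Theorem 5.1]{PS}, the convergence in (ii) holds with the weight $e^{\beta|\xi|}$ for every $\beta<1$. So the rescaled right-hand side of \eqref{bab} converges with the weight $e^{7|\xi|/4}$. Now shift the contour to the lines $|\re z|=3\kappa/2$, on which $|z\cot z-\gamma|\ge\kappa^2/C$. The rescaled residues and remainders converge, and (ii) follows.
\end{proof}

\section{Decay of an elastic collision outside the waves}\label{Sloc}

\subsection{Estimates of the nonlinear terms}

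Fix $\chi\in C_0^\infty(\R)$ equal to $1$ on $[-1,1]$, and introduce the local norms
$$
[h]_k(x)=\|\chi(\cdot-x)h\|_{H^k},\qquad k\in\mathbb Z .
$$
They are logarithmically convex in $k$, and $\|h\|_{k,a}$ is equivalent to $\|e^{ax}[h]_k\|_{L^2}$. A set of states is called \emph{admissible} if it is bounded in $H^\infty$ and $1+\eta$ is uniformly positive on it.

Let $B$ be the harmonic function in $D_\eta$ with $B_y=0$ for $y=0$ and $B=\eta+\frac12(u^2+v^2)$ on $S_\eta$. For a solution of \eqref{ww}, $-B$ is the time derivative of the velocity potential. Hence
\begin{equation}\label{energy}
\mathsf e_t+\mathsf f_x=0,\qquad\mathsf e=\frac{\eta^2}2+\frac12\int_0^{1+\eta}|\nabla\Psi|^2dy,\qquad\mathsf f=\int_0^{1+\eta}Bu\,dy .
\end{equation}

\begin{lemma}\label{Ltree}
Let $\beta<\pi/2$ and $n,k\ge1$. Uniformly for $U$ in an admissible set,
\begin{equation}\label{tree}
[\cF^{(n)}(U)(h_1,\dots,h_n)]_k(x)\le C\int_{\R^n}e^{-\beta\diam\{x,x_1,\dots,x_n\}}\prod_{j=1}^n[h_j]_{k+3}(x_j)\,dx_j .
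\end{equation}
The same holds for the maps $U\mapsto\mathsf e$ and $U\mapsto\mathsf f$.
\end{lemma}

\begin{proof}
Let $\beta<\beta'<\pi/2$ and choose $\delta>0$ with $\beta'(1+\delta)<\pi/2$. For a bounded Lipschitz function $\varphi(x)$ we have
$$
\int_{D_\eta}\nabla w\cdot\nabla(e^{2\varphi}w)=\int_{D_\eta}\Big(|\nabla(e^\varphi w)|^2-\varphi'^2(e^\varphi w)^2\Big).
$$
If $w$ vanishes on the bottom or on the surface, then $\int w_y^2\,dy\ge\frac{\pi^2}4(1+\eta)^{-2}\int w^2dy$. So this form is coercive when $|\varphi'|\le\beta'$ and $\varphi'=0$ on the set $\{\eta>\delta\}$. The measure of this set is uniformly bounded. Together with local elliptic estimates, this gives the following for the inhomogeneous versions of the problems defining $\Psi$ and $B$: if the data are supported near $x'$, then the local norms of the solution near $x$ are bounded by $Ce^{-\beta'|x-x'|}$ times the corresponding norms of the data.

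After the substitution $y=(1+\eta)y'$ both problems are posed in a fixed strip. Their coefficients are smooth functions of $y'$, $\eta(x)$, $\eta'(x)$ and $\eta''(x)$. Differentiate the problems $n$ times with respect to $U$. The derivatives of $\Psi$ and $B$, estimated locally in $H^{k+2}$ and $H^{k+1}$, are finite sums of terms built from $h_1,\dots,h_n$ by local multilinear operations and the two solution operators. Each term is therefore bounded by an integral over a tree which joins $x,x_1,\dots,x_n$ and whose edges carry the kernel $e^{-\beta'|\cdot|}$. The total length of the tree is at least $\diam\{x,x_1,\dots,x_n\}$. The excess $\beta'-\beta$ allows us to integrate over the inner vertices.
\end{proof}

By \eqref{tree}, the derivatives of $\cF$ extend to arguments of moderate exponential growth. We record two consequences of the lemma. The inequality between the arithmetic and geometric means gives
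\begin{equation}\label{diag}
[\cF^{(n)}(U)(h,\dots,h)]_k(x)\le C\int e^{-\beta|x-x'|}[h]_{k+3}^n(x')\,dx' .
\end{equation}
If $Q$ is a solitary wave and $a,a'\in[0,\kappa]$, then $ax-a'x_2\le\kappa\diam\{x,x_1,x_2\}+\kappa|x_1|$, and so
\begin{equation}\label{swap}
\|\cF''(U)(Q,h)\|_{k,a}\le C\|h\|_{k+3,a'} .
\end{equation}

\subsection{Monotonicity of the energy}

\begin{lemma}\label{Lflux}
Let $0<b<\pi/2$ and $c'>\sigma(b)/b$. For every admissible set there are $\delta,C>0$ such that, for all $U$ in this set and all $x_0\in\R$,
$$
\Big|\int w\,\mathsf f\,dx\Big|\le c'\int w\,\mathsf e\,dx+C\int_\Sigma w\,dx,\qquad w=e^{-b|x-x_0|},\quad\Sigma=\{x:[U]_{14}(x)>\delta\}.
$$
\end{lemma}

\begin{proof}
The quadratic parts of $\mathsf e$ and $\mathsf f$ are
$$
\mathsf e_2=\frac{\eta^2}2+\frac12\int_0^1|\nabla\Psi_0|^2dy,\qquad\mathsf f_2=\int_0^1B_0\,\partial_y\Psi_0\,dy,
$$
where $\Psi_0$ and $B_0$ solve the problems in the flat strip with the data $q$ and $\eta$. We have $B_0(\cdot,y)=p_y*\eta$, where the Poisson kernel $p_y$ is even, positive, has integral one, and satisfies
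$$
\int p_y(\tau)\cosh b\tau\,d\tau=\frac{\cos by}{\cos b}.
$$
Moreover $B_0^2\le p_y*\eta^2$ and $w(x+\tau)+w(x-\tau)\le2w(x)\cosh b\tau$. Therefore
$$
\iint wB_0^2\,dx\,dy\le\frac{\tan b}b\int w\eta^2dx,\qquad\text{and hence}\qquad\Big|\int w\,\mathsf f_2\Big|\le\frac{\sigma(b)}b\int w\,\mathsf e_2 .
$$
By Taylor's formula and \eqref{diag} for $\mathsf e$ and $\mathsf f$,
$$
\int w\big(|\mathsf e-\mathsf e_2|+|\mathsf f-\mathsf f_2|\big)\le C\int w[U]_4^3\le C\int w[U]_{-1}^2[U]_{14}\le C\delta\int w[U]_{-1}^2+C\int_\Sigma w .
$$
For $g\in C_0^\infty(\R)$, Green's formula gives $\int qg\,dx=\int_{D_\eta}\nabla\Psi\cdot\nabla\big(gy/(1+\eta)\big)$. Thus
\begin{equation}\label{trace}
[U]_{-1}^2(x)\le C\int_{|x'-x|\le C}\mathsf e\,dx',
\end{equation}
and the same argument in the flat strip gives \eqref{trace} with $\mathsf e_2$. It remains to take $\delta$ small.
\end{proof}

\begin{proposition}\label{Ploc}
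Let $U$ be an elastic collision. Then for all $k$ and all $b'<\kappa_2/2$
$$
[U(t)]_k(x)\le C\exp\big(-b'\operatorname{dist}(x,[c_1t,c_2t])\big),\qquad t\le0,\ x\in\R .
$$
\end{proposition}

\begin{proof}
The set $\{U(t)\}_{t\in\R}$ is admissible. Take $2b'<b<\kappa_2$ and $\sigma(b)/b<c'<c''<c_2$, and let $W(x)=\int_x^\infty e^{-b|\tau|}d\tau$. Fix $t\le0$ and $d\ge0$. For $t'\ge t$ put
$$
x_0(t')=c_1t-d+c'(t'-t),\qquad\mathcal E(t')=\int W(x-x_0(t'))\,\mathsf e(x,t')\,dx .
$$
By \eqref{el}, the set $\Sigma$ at time $t'$ lies to the right of $c_1t+c''(t'-t)-C$, where $C$ does not depend on $t$ and $t'$. By \eqref{energy} and Lemma \ref{Lflux},
$$
\mathcal E'(t')=\int w\,(c'\mathsf e-\mathsf f)\,dx\ge-Ce^{-bd-b(c''-c')(t'-t)} .
$$
Since $c'<c_2$ and $r^+\to0$, we have $\mathcal E(t')\to0$ as $t'\to+\infty$. Hence $\mathcal E(t)\le Ce^{-bd}$. This bounds the energy in the region $x<c_1t-d$.

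For the region $x>c_2t+d$ we use the weight $W(x_0(t')-x)$, where $x_0(t')=c_2t+d-c'(t-t')$ and $t'\le t$. The weighted energy now tends to zero as $t'\to-\infty$, and its derivative is at most $Ce^{-bd-b(c_2-c')(t-t')}$. So the energy in this region is also at most $Ce^{-bd}$.

By \eqref{trace}, the assertion holds for $k=-1$ with the exponent $b/2$. Interpolation with the bounded higher norms completes the proof.
\end{proof}

\section{Spectral problems}\label{Sspec}

\subsection{The linearized operator in conformal variables}

Let $h=(h_1,h_2)$ and $\phi=\partial_x^{-1}h_2-vh_1$, where $u$ and $v$ are taken on the surface of the solitary wave. The primitive $\partial_x^{-1}$ is normalized at an end where $h$ decays exponentially; in this section it is $\int_{-\infty}^x$. The equation $h_t=\cA h$ becomes
$$
\partial_th_1=\partial_x\big((c-u)h_1\big)+G\phi,\qquad\partial_t\phi=(c-u)\partial_x\phi-\big(1-(c-u)\partial_xv\big)h_1,
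$$
where $G$ is the Dirichlet--Neumann operator, see \cite[Sect.~2]{PS}. In the variable $\alpha$ we have $G=X'^{-1}N$. Put
$$
\cT h=(\zeta,\phi)=\big((c-u)h_1,\ \partial_x^{-1}h_2-vh_1\big)\circ X .
$$
Using \eqref{conf} and \eqref{P}, we get $\cT(\cA-\mu)\cT^{-1}=cm^{-1}\cL_\Lambda$, where $\Lambda=\mu/c$ and
\begin{equation}\label{L}
\cL_\Lambda(\zeta,\phi)=\big(\zeta'+N\phi-\Lambda m\zeta,\ \ \phi'-P\zeta-\Lambda m\phi\big).
\end{equation}
Integration by parts shows that $m^{-1}\cL_0$ is skew-symmetric with respect to the form
$$
\Omega\big((\zeta,\phi),(\zeta_1,\phi_1)\big)=\int m\,(\zeta\phi_1-\phi\zeta_1)\,d\alpha .
$$
The kernel of $\cL_0$ contains the translation mode
$$
\bw_*=c^{-1}\cT Q'=(Y'/m,\ 1-X'/m).
$$

Write $\cL_\Lambda=\cL^0_\Lambda-V_\Lambda$, where
$$
V_\Lambda(\zeta,\phi)=(\Lambda\widetilde m\zeta,\ \widetilde P\zeta+\Lambda\widetilde m\phi).
$$
The operator $\cL^0_\Lambda$ has constant coefficients, and the symbol of its inverse is
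\begin{equation}\label{symb}
\frac1{\Delta_\Lambda(z)}\begin{pmatrix}z-\Lambda&\sigma(z)^2\\ \gamma&z-\Lambda\end{pmatrix}.
\end{equation}
For $\re\Lambda>0$ the operator $\cL^0_\Lambda:H^1\to L^2$ is invertible and $V_\Lambda:H^1\to L^2$ is compact. So $\cL_\Lambda$ is a Fredholm operator of index zero. The reflection $(\zeta,\phi)(\alpha)\mapsto(\zeta,-\phi)(-\alpha)$ shows that $\cL_\Lambda$ and $\cL_{-\Lambda}$ are invertible simultaneously.

\subsection{The reflection coefficient}\label{SR}

Now let $Q=Q_1$, $c=c_1$, $\Lambda=\lambda/c_1$ and $\nu=\nu(\lambda)$. The tail of the second wave corresponds to the solution
$$
\bw^0=e^{\kappa_2\alpha}\Big(1,\ \frac\gamma{\kappa_2-\Lambda}\Big)
$$
of the equation $\cL^0_\Lambda\bw^0=0$. The function $V_\Lambda\bw^0$ decays exponentially, because $\kappa_2<\kappa_1$. If $\cL_\Lambda$ is invertible, then
$$
\bw=(\zeta,\phi)=\bw^0+\cL_\Lambda^{-1}V_\Lambda\bw^0
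$$
is the only solution of $\cL_\Lambda\bw=0$ with $\bw-\bw^0\in H^\infty$. In this case we define
\begin{equation}\label{R}
\cR=\int e^{-\nu\alpha}\big((\widetilde P-\varsigma\widetilde m)\zeta+\Lambda\widetilde m\phi\big)\,d\alpha,\qquad\varsigma=\frac{\gamma\Lambda}{\Lambda-\nu}=\gamma+\frac{\sqrt\gamma\,\nu}{\sigma(\nu)} .
\end{equation}
This number depends on $Q_2$ only through $\kappa_2$.

We have $\bw-\bw^0=(\cL^0_\Lambda)^{-1}V_\Lambda\bw$. Shift the contour to $\re z=\nu+\delta$. By Lemma \ref{Lroots} we cross only the pole $z=\nu$, and by \eqref{symb} the residue of the second component is $(\nu-\Lambda)\cR e^{\nu\alpha}/\Delta_\Lambda'(\nu)$. Therefore, together with all derivatives,
\begin{equation}\label{tail}
\bw=C_0\cR\,e^{\nu\alpha}\Big(1,\ -\frac\gamma{\Lambda-\nu}\Big)+O(e^{(\nu+\delta)\alpha})\quad\text{as $\alpha\to-\infty$},\qquad C_0\ne0 .
\end{equation}

Since $\Lambda\ne0$, skew-symmetry gives $\Omega(\bw,\bw_*)=0$. We integrate the term $Y'\phi$ by parts and use $\phi'=P\zeta+\Lambda m\phi$. This gives
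\begin{equation}\label{I}
\cI(\bw):=\int\big((m-X'+YP)\zeta+\Lambda Ym\phi\big)\,d\alpha=0 .
\end{equation}
The same identity holds for every element of the kernel of $\cL_\Lambda$.

\subsection{The obstruction to elastic collisions}

\begin{proposition}\label{Pobs}
If $\cL_{\lambda/c_1}$ is invertible and $\cR\ne0$, then $Q_1$ and $Q_2$ have no elastic collision satisfying \eqref{rate}.
\end{proposition}

\begin{proof}
Suppose that such a collision exists. We work in the frame where the crest of $Q_1$ is at $x=0$. The second wave is $\widetilde Q=Q_2(x-L)$, where $L=(c_2-c_1)t+\mathrm{const}$. Write $r=r^-$, and shift the time so that $r$ is small for $t\le0$. The proof consists of three steps.

(a) \emph{The equation for $r$.} Let $h^0=e^{\kappa_2x}e_+(\kappa_2)$. Then $\cA_0h^0=\lambda h^0$ by \eqref{free}. By Lemma \ref{Lprof}(i) there are $A>0$ and $\kappa'\in(\kappa_2,\min(\kappa_1,2\kappa_2))$ such that, for all $x$,
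\begin{equation}\label{three}
[\widetilde Q-Ae^{\lambda t}h^0]_k\le Ce^{\kappa'(x-L)},\qquad[\widetilde Q]_k\le Ce^{\kappa'(x-L)/2},\qquad[Q_1]_k\le C\min(1,e^{-\kappa'x}).
\end{equation}
From \eqref{ww} we get
$$
r_t=\cA r+Ae^{\lambda t}(\cA-\cA_0)h^0+E,\qquad E=-\partial_x(E_1+E_2+E_3+E_4),
$$
where
\begin{align*}
E_1&=\cF(Q_1+\widetilde Q+r)-\cF(Q_1+\widetilde Q)-\cF'(Q_1+\widetilde Q)r,\\
E_2&=\big(\cF'(Q_1+\widetilde Q)-\cF'(Q_1)\big)r,\\
E_3&=\cF(Q_1+\widetilde Q)-\cF(Q_1)-\cF(\widetilde Q)-\big(\cF'(Q_1)-\cF'(0)\big)\widetilde Q,\\
E_4&=\big(\cF'(Q_1)-\cF'(0)\big)(\widetilde Q-Ae^{\lambda t}h^0).
\end{align*}
Let $\omega_a=e^{-ax}+e^{-\kappa_2x/5}$, where $0<a<\kappa_2/5$. We claim that
\begin{equation}\label{E}
\int\omega_a|E|\,dx\le Ce^{(\lambda+\delta)t}\quad\text{for $t\le0$, with some $\delta=\delta(a)>0$}.
\end{equation}

The terms $E_3$ and $E_4$ are averages of $\cF'''(\cdot)(Q_1,\widetilde Q,\widetilde Q)$ and $\cF''(\cdot)(Q_1,\widetilde Q-Ae^{\lambda t}h^0)$ over admissible sets. By \eqref{three} and \eqref{tree} with $\beta>\kappa'$, their local norms are at most $Ce^{-\kappa'L}\min(1,e^{\kappa'x})$. So they contribute $O(e^{-\kappa'L})$ to the integral in \eqref{E}. Next, $[E_2]_1\le C\|r\|_4e^{-\kappa_2|x-L|}$, which contributes $O(\|r\|_4e^{-aL})$. Finally, Proposition \ref{Ploc} gives $[r]_k\le C\min(\|r\|_k,e^{2\kappa_2x/5})$, and hence
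\begin{equation}\label{rleft}
[r]_k(x)\le C\|r\|_k^{1/4}\min(1,e^{3\kappa_2x/10}).
\end{equation}
By \eqref{diag}, the contribution of $E_1$ is $O(\|r\|_4^{5/4})$. Since $e^{-\kappa_2L}$ is a multiple of $e^{\lambda t}$, the claim follows from \eqref{rate} with $\theta$ close to $\lambda$.

As $\alpha\to+\infty$ we have $X(\alpha)=\alpha+\mathrm{const}+O(e^{-\kappa_1\alpha})$. So a non-zero multiple of $\cT^{-1}\bw$ has the form $h^0+\tilde h$ with $\tilde h\in H^\infty$. Then $(\lambda-\cA)\tilde h=(\cA-\cA_0)h^0$, and
\begin{equation}\label{r1}
(\partial_t-\cA)\big(r-Ae^{\lambda t}\tilde h\big)=E .
\end{equation}

(b) \emph{Test solutions.} The function $\nu(\mu)$ extends holomorphically to a complex neighborhood of $(0,\lambda]$. By \eqref{nu} we may assume that $\re\mu>0$ and $0<\re\nu(\mu)<\kappa_2/5$ there. Put $\Lambda'=\mu/c_1$ and
$$
\bz^0_\mu=e^{-\nu(\mu)\alpha}\Big(1,\ \frac\gamma{\Lambda'-\nu(\mu)}\Big),\qquad\bz_\mu=\bz^0_\mu+\cL_{-\Lambda'}^{-1}V_{-\Lambda'}\bz^0_\mu .
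$$
Then $\cL_{-\Lambda'}\bz_\mu=0$. By the analytic Fredholm theorem, $\bz_\mu$ is meromorphic in $\mu$ and regular at $\mu=\lambda$. Since $\Delta_{-\Lambda'}(z)=\Delta_{\Lambda'}(-z)$, Lemma \ref{Lroots} shows that, together with all derivatives,
$$
\bz_\mu-\bz^0_\mu=O(\min(1,e^{-a\alpha}))\quad\text{for every $a<\nu(\re\mu)$}.
$$
Let $\Omega_\mu(h)=\Omega(\cT h,\bz_\mu)$. Near every regular point $\mu$ there is $a>0$ such that
\begin{equation}\label{Om}
|\Omega_\mu(h)|\le C\int\omega_a|h|\,dx .
\end{equation}
By skew-symmetry, $\Omega_\mu(\cA h)=\mu\,\Omega_\mu(h)$ for every $h\in H^\infty$ which decays at $-\infty$, with its derivatives, at a rate greater than $\re\nu(\mu)$. This applies to $r(t)$. By \eqref{tail} it also applies to $\tilde h$ when $\re\nu(\mu)<\nu$.

(c) \emph{The contradiction.} For $0<\mu<\lambda/4$ we have $e^{-\mu t}\Omega_\mu(r(t))\to0$ as $t\to-\infty$, by \eqref{rate}, \eqref{rleft} and \eqref{Om}. Applying $e^{-\mu t}\Omega_\mu$ to \eqref{r1} and integrating, we get
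\begin{equation}\label{key}
A\,\Omega_\mu(\tilde h)=\Omega_\mu(r(0))-\int_{-\infty}^0e^{-\mu t}\,\Omega_\mu(E(t))\,dt .
\end{equation}
Both sides are meromorphic near $(0,\lambda)$, so \eqref{key} holds on the whole of this interval. By \eqref{E}, \eqref{rleft} and \eqref{Om}, the right-hand side stays bounded as $\mu\uparrow\lambda$. On the other hand, \eqref{tail} and the form of $\bz_\mu^0$ give
$$
\Omega_\mu(\tilde h)=\frac{C_1\cR}{\nu-\nu(\mu)}+O(1),\qquad C_1\ne0 .
$$
Hence $\cR=0$, contrary to the assumption.
\end{proof}

\section{Positivity of $\cR$ for small $s$}\label{Ssmall}

\begin{proposition}\label{Psmall}
Let $Q_1=Q(s)$ with $s$ sufficiently small. Then $\cL_{\lambda/c_1}$ is invertible for all $\kappa_2\in(0,\kappa_1)$, and \eqref{Ras} holds. In particular $\cR>0$.
\end{proposition}

Put $\ep=\kappa_1$, $\rho=\kappa_2/\kappa_1$ and $\xi=\ep\alpha$. Uniformly in $\rho$ we have
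$$
\gamma=1-\frac{\ep^2}3+O(\ep^4),\qquad\Lambda=\frac{\ep^3l}6,\qquad l=\rho(1-\rho^2)(1+O(\ep^2)),\qquad\nu=\frac{\ep^3l}{12}(1+O(\ep^2)).
$$
Throughout this section the limits are taken as $(\ep,\rho)\to(0,\rho_0)$, where $\rho_0$ is any point of the closed interval $[0,1]$. We put $l_0=\rho_0(1-\rho_0^2)$. For functions of $\xi$ we write $f\Rightarrow g$ if $e^{|\xi|}(f-g)\to0$ uniformly.

We shall use the operator $\cH=1-\partial_\xi^2-3\Theta$. Since $\Theta''=\Theta-\frac32\Theta^2$, we have
\begin{equation}\label{H}
\cH\Theta'=0,\qquad\cH\Theta=-\tfrac32\Theta^2,\qquad\cH(\xi\Theta')=3\Theta^2-2\Theta .
\end{equation}
It is classical that $\cH$ is positive definite on the orthogonal complement of $\Theta$ and $\Theta'$, see \cite{We}.

\subsection{Expansion of the coefficients}

By Lemma \ref{Lprof}(ii), \eqref{conf} and \eqref{P}, the following relations hold up to terms $O(\ep^6e^{-|\xi|})$. The primes in them denote derivatives with respect to $\alpha$.
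$$
X'=1+Y-\tfrac13Y'',\qquad\widetilde m=\big(2-\tfrac23\ep^2\big)Y+4Y^2,\qquad\widetilde P=\big(3-\tfrac53\ep^2\big)Y+6Y^2+\tfrac23Y'' .
$$
Since $\varsigma=2-\frac12\ep^2+O(\ep^4)$, we get with the same accuracy
\begin{align*}
\widetilde P-\varsigma\widetilde m&=\big(-1+\tfrac23\ep^2\big)Y-2Y^2+\tfrac23Y'',\\
m-X'+YP&=(2-\ep^2)Y+7Y^2+\tfrac13Y'' .
\end{align*}
Thus the leading terms cancel in the sum $\cR+\frac12\cI$, and this sum equals $\cR$ by \eqref{I}. For this reason we shall need only the leading term of $\bw$.

Introduce the unknown $\bu=(\zeta,p)$, where $p=\ep l\phi$, considered as a function of $\xi$. Then
\begin{equation}\label{IR}
\ep^{-1}\cI=\int(i_1\zeta+i_2p)\,d\xi,\qquad\ep^{-3}\big(\cR+\tfrac12\cI\big)=\int\big((j_0+lj_1)\zeta+j_2p\big)\,d\xi,
\end{equation}
where
\begin{gather*}
i_1=\ep^{-2}(m-X'+YP),\qquad i_2=\tfrac16Ym,\qquad j_0=\ep^{-4}\big(\widetilde P-\varsigma\widetilde m+\tfrac12(m-X'+YP)\big),\\
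j_1=\ep^{-4}l^{-1}(e^{-\nu\alpha}-1)(\widetilde P-\varsigma\widetilde m),\qquad j_2=\tfrac16\ep^{-2}\big(e^{-\nu\alpha}\widetilde m+\tfrac12Ym\big).
\end{gather*}
The functions $i_1$ and $j_0$ are even, and
\begin{equation}\label{lim1}
i_1\Rightarrow\tfrac23\Theta,\qquad i_2\Rightarrow0,\qquad j_0\Rightarrow\tfrac1{18}\Theta+\tfrac16\Theta^2+\tfrac5{18}\Theta''=\tfrac13\Theta-\tfrac14\Theta^2 .
\end{equation}
Since $\nu\alpha=\frac1{12}\ep^2l\xi\,(1+O(\ep^2))$, we also have
\begin{equation}\label{lim2}
\big|\xi^{-1}j_1-\tfrac1{36}\Theta\big|+\big|j_2-\tfrac5{36}\Theta\big|\le o(1)\,(1+l|\xi|)(1+e^{-\nu\alpha})e^{-|\xi|} .
\end{equation}

\subsection{The long wave limit of the spectral problem}

By \eqref{symb}, the equation for $\bw$ is equivalent to
\begin{equation}\label{LS}
\bu=\bu^0+MW\bu,\qquad\bu^0=e^{\rho\xi}\big(1,\ (1-\rho^2)(1+O(\ep^2))\big).
\end{equation}
Here $W\bu=(\ep^{-2}\widetilde m\zeta,\ \ep^{-2}\widetilde P\zeta+\frac16\widetilde mp)$, and $M$ is the Fourier multiplier in $\xi$ with the symbol
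$$
M(k)=\frac1{\Delta_\Lambda(z)}\begin{pmatrix}\ep^2\Lambda(z-\Lambda)&\ep^2\sigma(z)^2\\6\gamma\Lambda^2&6\Lambda(z-\Lambda)\end{pmatrix},\qquad z=i\ep k .
$$
The coefficients of $W$ converge in the sense of $\Rightarrow$ to those of $W_0\bu=(\frac23\Theta\zeta,\Theta\zeta)$. Factorizing $\Delta_\Lambda=(z+\sqrt\gamma\sigma-\Lambda)(z-\sqrt\gamma\sigma-\Lambda)$, we find for imaginary $z$
\begin{equation}\label{low}
C|\Delta_\Lambda(z)|\ge(\Lambda+|z|)\big(\Lambda+|z|(\ep^2+\min(|z|^2,1))\big).
\end{equation}
Hence $|M(k)|\le C\ep^2+C(1+|k|)^{-1}$. For $k\ne0$,
$$
M(k)\to M_0(k)=\frac3{ik(1+k^2)-l_0}\begin{pmatrix}0&ik\\0&l_0\end{pmatrix}.
$$
It follows that $MW$ converges in the operator norm of $L^2$ to the compact operator $M_0W_0$. Indeed, the contribution of large $|k|$ is uniformly small, and the rest converges in the Hilbert--Schmidt norm.

At $\rho_0=0$ and $\rho_0=1$ the operator $I-M_0W_0$ is not invertible, because of the translation mode. So we separate this mode. In the new variables $3\ep^{-3}\bw_*$ becomes $\bu_*=(\zeta_*,lp_*)$, where
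$$
\zeta_*=\Theta_\ep'/m\Rightarrow\Theta'\ \text{ is odd},\qquad p_*=3\ep^{-2}(1-X'/m)\Rightarrow\Theta .
$$
The relation $\cL_\Lambda\bw_*=-\Lambda m\bw_*$ becomes
$$
(I-MW)\bu_*=-l\,\mathbf d,\qquad\mathbf d=M\big(\ep^{-2}l^{-1}\Theta'_\ep,\ \tfrac16mp_*\big).
$$
The first column of $M$, multiplied by $ik\ep^{-2}l^{-1}$, equals $\Delta_\Lambda^{-1}\big(\frac16\ep^2z(z-\Lambda),\ \gamma\Lambda z\big)$. By \eqref{low} it is uniformly bounded, and it converges for $k\neq0$ to one sixth of the second column of $M_0$. Therefore $\mathbf d\to M_0(0,\Theta/3)$ in $L^2$.

We represent a solution of \eqref{LS} as
\begin{equation}\label{dec}
(1-\rho)\bu=(1-\rho)\bu^0+\tau l^{-1}\bu_*+\tilde\bu,\qquad\tilde\bu=(\tilde\zeta,\tilde p)\in L^2,\quad\tilde\zeta\perp\Theta',\quad\tau\in\R .
\end{equation}
Then \eqref{LS} and \eqref{I} give the system
\begin{equation}\label{bord}
\begin{split}
(I-MW)\tilde\bu-\tau\mathbf d&=(1-\rho)MW\bu^0,\\
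\int(i_1\tilde\zeta+i_2\tilde p)\,d\xi+\tau\int i_2p_*\,d\xi&=-(1-\rho)\int(i_1,i_2)\cdot\bu^0\,d\xi .
\end{split}
\end{equation}
Here we used that $i_1$ is even and $\zeta_*$ is odd. Since $l\le C(1-\rho)$, we have
\begin{equation}\label{mom}
(1-\rho)\int(1+l|\xi|)^2e^{\rho\xi-|\xi|}\,d\xi\le C,\qquad\int\Theta e^{\rho\xi}\,d\xi=\frac{4\pi\rho}{\sin\pi\rho}.
\end{equation}
So the right-hand sides of \eqref{bord} converge in $L^2\times\R$. In the case $\rho_0=1$ the first of them is $O(\sqrt{1-\rho})$.

The operator on the left of \eqref{bord} converges in norm. Let $(\tilde\bu,\tau)$ belong to the kernel of its limit. Then
$$
(\cH\tilde\zeta-\tau\Theta)'=l_0\tilde\zeta,\qquad\tilde\zeta\perp\Theta,\quad\tilde\zeta\perp\Theta' .
$$
If $l_0>0$, we multiply this equation by $\cH\tilde\zeta-\tau\Theta$ and integrate. If $l_0=0$, then $\cH\tilde\zeta=\tau\Theta$. In both cases $\int\tilde\zeta\,\cH\tilde\zeta\,d\xi=0$. Hence $\tilde\zeta=0$, and then $\tau=0$ and $\tilde p=0$.

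Thus the limit operator is injective. Since $M_0W_0$ is compact, it is bounded from below, and the same holds uniformly for $(\ep,\rho)$ near $(0,\rho_0)$. This has two consequences. First, an element of the kernel of $\cL_\Lambda$ gives a solution of the homogeneous system \eqref{bord}, and so it vanishes. By compactness of $[0,1]$, the operator $\cL_\Lambda$ is invertible for small $\ep$ and all $\rho\in(0,1)$. Second, the solution $(\tilde\bu,\tau)$ of \eqref{bord} converges in $L^2\times\R$.

\subsection{Proof of Proposition \ref{Psmall}}

Insert \eqref{dec} into the second formula in \eqref{IR}. By \eqref{lim1}, \eqref{lim2} and \eqref{mom}, the contributions of $(1-\rho)\bu^0$ and $\tilde\bu$ converge. Since $j_0$ is even, the contribution of the translation mode is $\tau\int(j_1\zeta_*+j_2p_*)\,d\xi$, which also converges. So $(1-\rho)\ep^{-3}\cR$ has a limit $g(\rho_0)$ at every point $(0,\rho_0)$ with $\rho_0\in[0,1]$. It follows that $g$ is continuous on $[0,1]$ and that the convergence is uniform. Hence it suffices to find $g$ on $(0,1)$.

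Let $0<\rho_0<1$, and write $\rho$, $l$ for $\rho_0$, $l_0$. The limit of $\bu$ is the unique solution of
$$
p=\cH\zeta,\qquad p'=l\zeta,\qquad\zeta-e^{\rho\xi}\in L^2,
$$
and it satisfies $\int\Theta\zeta\,d\xi=0$. This is the linearized Korteweg--de Vries equation. A direct substitution confirms its classical solution
$$
\zeta=\frac1{\rho(1-\rho)^2}\frac d{d\xi}\Big(e^{\rho\xi}(\rho-T)^2\Big),\qquad T=\tanh\frac\xi2 .
$$
By \eqref{H},
$$
\int\Theta p\,d\xi=-\frac32\int\Theta^2\zeta\,d\xi,\qquad l\int\xi\Theta\zeta\,d\xi=-\int\zeta\,\cH(\Theta+\xi\Theta')\,d\xi=-\frac32\int\Theta^2\zeta\,d\xi .
$$
Therefore
$$
\ep^{-3}\cR\to\int\Big(\big(\tfrac13\Theta-\tfrac14\Theta^2+\tfrac l{36}\xi\Theta\big)\zeta+\tfrac5{36}\Theta p\Big)d\xi=-\frac12\int\Theta^2\zeta\,d\xi .
$$
We integrate by parts and take $T$ as the variable of integration. With $\varpi=(1+T)^{1+\rho}(1-T)^{1-\rho}$ we get
$$
\int\Theta^2\zeta\,d\xi=\frac4{\rho(1-\rho)^2}\int_{-1}^1T(\rho-T)^2\varpi\,dT,\qquad\int_{-1}^1\varpi\,dT=\frac43(1-\rho^2)\frac{\pi\rho}{\sin\pi\rho}.
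$$
The mean values of $T$, $T^2$ and $T^3$ with the weight $\varpi$ are $\rho/2$, $(1+\rho^2)/5$ and $\rho(7+2\rho^2)/30$. So the mean value of $T(\rho-T)^2$ is $-\rho(1-\rho^2)/6$, and
$$
g(\rho)=\frac49(1-\rho)(1+\rho)^2\frac{\pi\rho}{\sin\pi\rho}.
$$
This function is positive on $[0,1]$, with $g(0)=4/9$ and $g(1)=16/9$. This proves \eqref{Ras}.\qed

\section{Proofs of Theorems \ref{T1} and \ref{T2}}\label{Sproof}

\subsection{The main steps of the proofs}

Two facts remain to be proved.

\begin{proposition}\label{Prate}
If $Q_1$ and $Q_2$ are linearly stable, then every elastic collision of these waves satisfies \eqref{rate}.
\end{proposition}

\begin{proposition}\label{Pan}
There are discrete sets $S\subset(0,\infty)$ and $E_s\subset(1,c(s))$, $s\notin S$, such that $\cL_{\lambda/c_1}$ is invertible and $\cR\ne0$ whenever $Q_1=Q(s)$, $s\notin S$ and $c_2\in(1,c(s))\setminus E_s$.
\end{proposition}

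Theorem \ref{T1} follows from Theorem \ref{TPS} and Propositions \ref{Prate}, \ref{Psmall} and \ref{Pobs}. Theorem \ref{T2}(i) follows from Propositions \ref{Pan} and \ref{Pobs}, and then Proposition \ref{Prate} gives Theorem \ref{T2}(ii).

\subsection{Solutions converging to one stable wave}

Let $Q$ be linearly stable. The spectral projection corresponding to the zero eigenvalue is
$$
\cP h=\pi_1(h)Q'+\pi_2(h)\partial_cQ .
$$
The functionals $\pi_j$ are given by linear combinations of $JQ$ and $\int_{-\infty}^xJ\partial_cQ$. These functions are smooth, bounded and belong to $H^\infty_{-a_0}$. So $\cP$ is bounded in $H^k_a$ for $0<a\le a_0$. Since $\cA\partial_cQ=-Q'$, we have
$$
\pi_1(\cA h)=-\pi_2(h),\qquad\pi_2(\cA h)=0 .
$$

\begin{lemma}\label{Lsemi}
For every $a\in(0,a_0]$ and every $k$ there are $k'$ and $\delta>0$ such that
$$
\|e^{t\cA}(I-\cP)h\|_{k,a}\le Ce^{-\delta t}\|h\|_{k',a},\qquad t\ge0 .
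$$
\end{lemma}

\begin{proof}
The second component of $\cL_0(\zeta,\phi)$ controls $\phi'$, and then the first one controls $\zeta'$. Hence $\|h\|_{k,a_0}$ is bounded by the weighted energy norms of finitely many functions $\cA^jh$. Since $\cA$ commutes with the semigroup and with $\cP$, this proves the lemma for $a=a_0$.

Let $a<a_0$. We take $h\in C_0^\infty$; the operator is then extended by continuity. By \eqref{swap}, the operator $\cV=\cA-\cA_0$ maps each of the spaces $H^{k+4}_a$, $H^{k+4}_{a_0}$ into $H^k_a\cap H^k_{a_0}$. Put $h(t)=e^{t\cA}(I-\cP)h$. Duhamel's formula gives
\begin{align*}
\cV h(t)&=\cV(I-\cP)e^{t\cA_0}h+\int_0^t\cV e^{(t-t')\cA}(I-\cP)\cV e^{t'\cA_0}h\,dt',\\
h(t)&=e^{t\cA_0}h(0)+\int_0^te^{(t-t')\cA_0}\cV h(t')\,dt' .
\end{align*}
The first identity, \eqref{freedec} and the case $a=a_0$ show that $\cV h(t)$ decays exponentially in $H^{k+1}_a$. The second identity then gives the required estimate.
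\end{proof}

\begin{lemma}\label{Lone}
Let $0<a\le a_0/2$ and $\theta>0$. Suppose that, for large negative $t$,
$$
r_t=\partial_x\big(cr-\cF(Q+r)+\cF(Q)\big)+G,\qquad\|G\|_{k,a}=O(e^{\theta t})\ \text{ for all $k$},
$$
and that $r\to0$ in $H^\infty$ and in $H^\infty_a$ as $t\to-\infty$. Then $\|r\|_{k,a}=O(e^{\theta t})$ for all $k$.
\end{lemma}

\begin{proof}
By the implicit function theorem there is a function $y(t)\to0$ such that $\tilde r=(Q+r)(\cdot+y)-Q$ satisfies $\pi_1(\tilde r)=0$. Then $\tilde r\to0$ in the same spaces as $r$, and
\begin{equation}\label{mod}
\tilde r_t=\cA\tilde r+\dot yQ'+\dot y\tilde r_x-\partial_x\mathcal N+G(\cdot+y),\qquad\mathcal N=\cF(Q+\tilde r)-\cF(Q)-\cF'(Q)\tilde r .
\end{equation}
Put $n(t)=\sup_{t'\le t}\|\tilde r(t')\|_{4,a}$ and $b=\pi_2(\tilde r)$. The kernels of $\pi_j$ are $O(e^{2ax})$, so \eqref{diag} gives $\pi_j(\partial_x\mathcal N)=O(n^2)$. Applying $\pi_1$ and $\pi_2$ to \eqref{mod}, we obtain
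\begin{equation}\label{yb}
\dot y=b+O(n^2+e^{\theta t}),\qquad\dot b=O(n^2+e^{\theta t}).
\end{equation}

The loss of derivatives in Lemma \ref{Lsemi} is harmless. Indeed, \eqref{diag} and the inequality $[\tilde r]_{k+3}^2\le[\tilde r]_0[\tilde r]_{2k+6}$ give, for every $k$,
$$
\|\mathcal N\|_{k,a}\le C\|\tilde r\|_{0,a}\|\tilde r\|_{2k+6}=o(1)\,n,\qquad\|\dot y\tilde r_x\|_{k,a}=o(1)\,(n+e^{\theta t}).
$$
We apply $I-\cP$ to \eqref{mod} and use Duhamel's formula on $(-\infty,t]$. Since $\cP\tilde r=b\,\partial_cQ$, we get for every $k$
\begin{equation}\label{duh}
\|\tilde r(t)\|_{k,a}\le C|b(t)|+o(1)\,n(t)+Ce^{\theta t}.
\end{equation}

Let $n_1=n+e^{\theta t/2}$. This function is non-decreasing. Integrating \eqref{yb} over $[t-T,t]$, we find
$$
T|b(t)|\le2\sup_{t'\le t}|y(t')|+C(T+T^2)\,n_1(t)^2 .
$$
Take $T=\delta/n_1(t)$ with an arbitrarily small fixed $\delta>0$. Since $y\to0$, this shows that $b=o(n_1)$. By \eqref{duh} we have $n=o(n_1)$, and hence $n=O(e^{\theta t/2})$. Now \eqref{yb}, integrated from $-\infty$, gives $b=O(e^{\theta t})$ and $y=O(e^{\theta t})$. It remains to use \eqref{duh} again, first for $k=4$ and then for all $k$.
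\end{proof}

\subsection{Proof of Proposition \ref{Prate}}

Let $r=r^-$, $x_j=c_jt+x_j^-$ and $L=x_2-x_1$. In this subsection $Q_j$ denotes the wave with crest at $x_j$. We write $n_j(a)$ for the norms $\|e^{a(x-x_j)}r\|_{H^k}$. All estimates below hold for every $k$, possibly with a larger $k$ on the right-hand side. Fix $\bar a>0$ which is less than $\kappa_2/2$, less than $\kappa_1-\kappa_2$, and less than $a_0/2$ for both waves.

In the frame of the wave $Q_j$, the function $r$ satisfies the equation of Lemma \ref{Lone} with
$$
G_j=-\partial_x\big(\cF(Q_i+Q_j+r)-\cF(Q_i)-\cF(Q_j+r)\big),\qquad i\ne j .
$$
The expression in parentheses is an average of $\cF''(\cdot)(Q_i,Q_j+r)$. By \eqref{tree} with $\beta>\kappa_1$,
$$
[\cF''(\cdot)(Q_1,Q_2)]_k(x)\le Ce^{-\kappa_2L}e^{-(\kappa_1-\kappa_2)|x-x_1|} .
$$
Together with \eqref{swap} this gives, for $a,a'\in[0,\bar a]$,
\begin{align}
\|e^{a(x-x_2)}G_2\|_{H^k}&\le Ce^{-aL}\big(e^{-\kappa_2L}+n_1(a')\big),\label{G2}\\
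\|e^{a(x-x_1)}G_1\|_{H^k}&\le C\big(e^{-\kappa_2L}+e^{aL}n_2(a')\big).\label{G1}
\end{align}

By Proposition \ref{Ploc} and \eqref{el} we have $n_2(\bar a)\to0$. So Lemma \ref{Lone} applies to the second wave with the weight $\bar a$. Using \eqref{G2} with $a'=0$, we get $n_2(\bar a)=O(e^{-\bar aL})$, which means that $n_1(\bar a)$ is bounded. Fix $a\in(0,\bar a)$. By interpolation $n_1(a)\to0$, so Lemma \ref{Lone} also applies to the first wave with the weight $a$.

Suppose that $n_1(a)=O(e^{-\vartheta L})$ for some $\vartheta\in[0,\kappa_2]$. Then \eqref{G2} and Lemma \ref{Lone} give $n_2(\bar a)=O(e^{-(\vartheta+\bar a)L})$. Next, \eqref{G1} and Lemma \ref{Lone} give
$$
n_1(a)=O\big(e^{-\min(\kappa_2,\ \vartheta+\bar a-a)L}\big).
$$
Starting from $\vartheta=0$, after finitely many steps we arrive at $n_1(a)=O(e^{-\kappa_2L})=O(e^{\lambda t})$.

Here $a>0$ is arbitrarily small, and $n_1(-\kappa_2/3)$ is bounded by Proposition \ref{Ploc}. H\"older's inequality between these two weights gives \eqref{rate}.\qed

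\subsection{Proof of Proposition \ref{Pan}}

For $(s,\rho)\in(0,\infty)\times(0,1)$ we take $Q_1=Q(s)$ and $\kappa_2=\rho\kappa(s)$. Let $Z$ be the set of points $(s,\rho)$ at which either $\cL_{\lambda/c_1}$ is not invertible or $\cR=0$.

Near a given point we use the analytic parametrization from Theorem \ref{Tbranch}. By Lemma \ref{Lprof}(iii), the operator $\cL_\Lambda:H^1\to L^2$, the function $V_\Lambda\bw^0\in L^2$, the functional \eqref{R} on $L^2$ and its value at $\bw^0$ are analytic in both parameters. Since $\cL_\Lambda$ is a Fredholm operator of index zero, the Lyapunov--Schmidt reduction gives a local analytic function $d$ such that $\cL_\Lambda$ is invertible exactly where $d\ne0$, and $d\,\cL_\Lambda^{-1}$ is analytic. Then $d\cR$ is analytic, and $Z$ is locally the zero set of the analytic function $d^2\cR$.

It follows that the interior of $Z$ is both open and closed in the connected set $(0,\infty)\times(0,1)$. By Proposition \ref{Psmall}, $Z$ contains no points with small $s$. Hence $Z$ has no interior points.

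For fixed $s$ the set $\{\rho:(s,\rho)\in Z\}$ is either discrete or equal to $(0,1)$. Let $S$ be the set of those $s$ for which it equals $(0,1)$. If $S$ had an accumulation point $s_0>0$, then $d^2\cR$ would vanish identically near $(s_0,1/2)$, which is impossible. So $S$ is discrete. For $s\notin S$ we define $E_s$ as the set of speeds $c_2=\sigma(\kappa_2)/\kappa_2$ corresponding to the points $(s,\rho)\in Z$.\qed

\end{document}
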